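\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[Torsion in the cohomology of complex varieties]{Doubly exponential bounds for torsion in the cohomology of complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Betti numbers of a complex algebraic set defined by equations of degree $m$ in $N$ variables are at most $m^{O(N)}$. For the torsion in its integral cohomology, triangulation gives a bound which is triply exponential in $N$. We show that the torsion in the compactly supported cohomology of any such set, affine or projective, has order at most $\exp(m^{O(N)})$. This is optimal up to the implied constant. The proof expresses the torsion through intersection numbers of vanishing cycles on a nearby smooth variety, and estimates these numbers using the Hodge norm.
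\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the integral cohomology of the zero set of a system of complex polynomials. We bound the order of its torsion subgroup in terms of the number of variables and the degree.

Let $Z$ be a subset of $\CC^N$ or $\PP^N$ defined by equations of degree at most $m$, where $m\geq 2$. The following question is classical.

\begin{question}
How large can the Betti numbers of $Z$ be?
\end{question}

Milnor \cite{Mil64} and Thom \cite{Tho65}, following Oleinik and Petrovskii, showed that they are at most $m^{O(N)}$. Katz \cite{Kat01} proved bounds of this kind for compactly supported cohomology in every characteristic. A grid of $m^N$ points shows that the shape of the bound is correct. These methods also bound the number of generators of the integral cohomology. They do not bound the orders of the generators, which leaves a second question.

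\begin{question}\label{q:torsion}
How large can the torsion in the integral cohomology of $Z$ be?
\end{question}

The general approach to Question \ref{q:torsion} is to triangulate $Z$. Cylindrical decomposition produces a triangulation with $m^{2^{O(N)}}$ simplices \cite[Chapters 5 and 11]{BPR06}. Hadamard's inequality, applied to the boundary matrices, then bounds the order of the torsion by
$$\exp\left(m^{2^{O(N)}}\right).$$
Smaller complexes are available if one only wants the homology up to a fixed degree \cite{BK23}. For smooth projective varieties, Kweon \cite{Kwe21} gave explicit bounds for the torsion of the N\'eron-Severi group, which over $\CC$ is the torsion of $H^2$. Kweon and Venkatesh \cite{KV25} bounded the torsion of such varieties in all degrees, in order to make Deligne's gcd theorem effective. As far as we know, the previous bounds that hold in all degrees are at least triply exponential in $N$.

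We show that the true growth is doubly exponential. For a finitely generated abelian group $A$, write $\tors A$ for the order of its torsion subgroup. A short form of our answer to Question \ref{q:torsion} is as follows.

\begin{theorem}\label{simplified}
If $Z\subset\CC^N$ or $Z\subset \PP^N$ is defined by equations of degree at most $m$, then
$$\tors H^*_c(Z;\ZZ)\leq \exp\left(m^{CN}\right).$$
Apart from the value of the absolute constant $C$, this cannot be improved.
\end{theorem}

Throughout, $C$ and $c$ stand for positive absolute constants whose values may change from line to line. If $Z$ is projective, then $H^*_c$ is ordinary cohomology. If $Z$ is smooth, then by Poincar\'e duality $H^*_c$, $H^*$ and $H_*$ have torsion subgroups of the same order.

Morse theory gives a cell complex with the right number of cells, and B\'ezout's theorem counts them. Torsion depends on the attaching maps. These are defined by following a flow, so B\'ezout's theorem says nothing about them. We control the attaching maps by measuring cycles in the Hodge norm. This norm changes at a bounded rate in a holomorphic family, and the rate does not depend on the rank of the homology.

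\subsection{Statement of main results}

We begin with the lower bound, which is elementary.

\begin{theorem}\label{lower bound}
For $m\geq 2$ and $N\geq 6$, there is a smooth $Z\subset\CC^N$ defined by equations of degree at most $m$ with
$$\tors H^*_c(Z;\ZZ)\geq 2^{m^{N-6}}.$$
For $m\geq 3$ and $N\geq C$, there is a smooth connected $Z\subset\PP^N$ defined by equations of degree at most $m$ with $\tors H^*(Z;\ZZ)\geq \exp(m^{cN})$.
\end{theorem}

Our main result is the upper bound.

\begin{theorem}\label{upper bound}
Let $m\geq 2$ and $N\geq 1$. Let $Z\subset\CC^N$ or $Z\subset\PP^N$ be the common zero set of a collection of polynomials of degree at most $m$. Then
$$\log\tors H^*_c(Z;\ZZ)\leq (Cm)^{3N}\log m.$$
The same bound holds for the homology of the complement of $Z$.
\end{theorem}

\begin{remark}
There is no condition on the number of equations or on their coefficients. The set $Z$ may be singular and reducible, and the equations need only define it as a set.
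\end{remark}

\begin{remark}
Theorems \ref{lower bound} and \ref{upper bound} imply Theorem \ref{simplified}. They do not determine the constant in it. For $N$ large and $m$ much larger, they place the best constant between about $1$ and $3$. We also do not treat the ordinary cohomology of singular affine sets.
\end{remark}

For smooth projective varieties we deduce two further statements. The first does not involve the ambient space.

\begin{cor}\label{degree}
A smooth complex projective variety $X$ of dimension $n$ and degree $d\geq 2$ satisfies
$$\log\tors H^*(X;\ZZ)\leq (Cd)^{6n+3}\log d.$$
\end{cor}

The second provides a prime of singly exponential size modulo which the cohomology behaves as it does over $\QQ$.

\begin{cor}\label{good prime}
Let $X\subset\PP^N$ be smooth, connected, of dimension $n$ and defined by equations of degree at most $m$. Let $h$ be the hyperplane class. There is a prime
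$$\ell\leq (Cm)^{3N+3}\log m$$
such that $H^*(X;\ZZ)$ has no $\ell$-torsion and $h^k:H^{n-k}(X;\mathbb{F}_\ell)\to H^{n+k}(X;\mathbb{F}_\ell)$ is an isomorphism for all $0\leq k\leq n$.
\end{cor}

\subsection{Key ideas in the proof of Theorem \ref{upper bound}}

The proof has three steps.

\begin{enumerate}

\item Take a Lefschetz pencil on a smooth projective variety and join the origin to each critical value by a straight segment. Each segment gives a vanishing cycle. Near its critical value the cycle has small Hodge norm, and along the segment the norm grows at most exponentially in the hyperbolic length. If there are $\mu$ critical values and they are separated at scale $1/R$, this length is at most $C\mu\log\log R$. This bounds the intersection numbers of the vanishing cycles. The estimates are proved in Section \ref{sec:hodge} and applied in Section \ref{sec:separated}.

\item The number $R$ can be arbitrarily large. However, the intersection numbers are constant on the connected components of a semialgebraic set of pencils. Each component contains a pencil for which $R$ is doubly exponential in the number of parameters. Since only $\log\log R$ enters step (1), the resulting bound is singly exponential in the number of parameters. This is Section \ref{sec:uniform}.

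\item The complement of $Z$ is homotopy equivalent to the complement $U$ of a hypersurface $\{F=0\}$ in $\PP^N\times\PP^N$. The homology of $U$ is presented by vanishing cycles in its generic linear sections. We place a large compact part of such a section inside a smooth projective double cover $z^2=B$, where $B$ is close to $F^2$. We show that the relevant homology group injects, and that vanishing cycles go to vanishing cycles. The torsion is then at most a minor of the matrix bounded in step (2). This is Section \ref{sec:torsion}.

\end{enumerate}

\subsection{Comments and references}

Period maps decrease distances, by work of Griffiths and Schmid \cite{GS69}. The idea of using this to bound integral monodromy by hyperbolic length is due to Deligne \cite{Del87}. We need a form of the estimate in which the constant depends on the weight and not on the rank, and we include a proof. It is a comparison with a Toda system, of the kind used for Higgs bundles by Dai and Li \cite{DL20}.

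Binyamini, Novikov and Yakovenko \cite{BNY10} used the fact that a universal family is defined over $\QQ$, together with effective real algebraic geometry, to bound the number of zeros of Abelian integrals uniformly in the parameters. Step (2) follows the same principle.

Dimca and Papadima \cite{DP03} studied complements of arbitrary hypersurfaces by the affine Lefschetz theorem. The injectivity in step (3) rests on the theorem of Andreotti and Frankel \cite{AF59}, used as in the work of Andreotti and Narasimhan on Runge pairs \cite{AN62}. The passage from several equations to one is the Cayley trick.

\section{Preliminaries}

Homology has integer coefficients unless others are indicated.

\subsection{Lefschetz pencils}\label{sec:pencils}

Let $X\subset\PP^K$ be a smooth connected projective variety of dimension $n\geq 2$. A pair of linear forms $(s_0,s_1)$ is a Lefschetz pencil if the following two conditions hold. The linear spaces $\{s_0=0\}$ and $\{s_0=s_1=0\}$ are transverse to $X$. The function $t=s_1/s_0$ on $X\setminus\{s_0=0\}$ has only nondegenerate critical points, and they have distinct values $t_1,\dots,t_\mu$. We write $Y_t=X\cap\{s_1=ts_0\}$.

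\begin{definition}
A Lefschetz pencil is radial if every $t_i$ is nonzero and no two of them lie on the same ray from $0$. For $R\geq 16$, it is $R$-separated if
$$1/R\leq |t_i|\leq R\quad\text{and}\quad \dist(t_j,[0,t_i])\geq 1/R$$
for all $i$ and all $j\neq i$.
\end{definition}

A pencil is radial exactly when it is $R$-separated for some $R$.

Near the $i$th critical point there are coordinates in which $t-t_i=w_1^2+\dots+w_n^2$. For $t$ near $t_i$, the set $\sqrt{t-t_i}\cdot S^{n-1}$ is a sphere in $Y_t$, which we call the standard sphere. If the pencil is radial, we may carry this sphere to $Y_0$ through a continuous family of spheres in the fibers over $[0,t_i)$. The resulting class
$$\delta_i\in H_{n-1}(Y_0)$$
is independent of the family, and is well defined up to sign. We call $\delta_1,\dots,\delta_\mu$ the radial vanishing cycles.

Let $Q$ be the intersection form on $H_{n-1}(Y_t)$. We identify this group with $H^{n-1}(Y_t)$. The following facts can be found in \cite{Lam81} and \cite[Chapters 2 and 3]{Voi03}. The last statement in (2) is a form of the hard Lefschetz theorem.

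\begin{prop}\label{pencil facts}
\begin{enumerate}
\item If $\{s_1=0\}$ is transverse to $X$, then $(s_0,s_1)$ is a Lefschetz pencil for all $s_0$ in a dense Zariski open set.
\item The $\delta_i$ are primitive cohomology classes. They generate the kernel of $H_{n-1}(Y_0)\to H_{n-1}(X)$. The form $Q$ is nondegenerate on their rational span.
\item The monodromy around a small circle centered at $t_i$ is $x\mapsto x\pm Q(x,\delta)\delta$, where $\delta$ is the class of the standard sphere.
\end{enumerate}
\end{prop}

Replacing $s_0$ by $s_0+\lambda s_1$ translates all the numbers $1/t_i$ by $\lambda$. So in (1), the $s_0$ for which the pencil is radial are also dense. The critical points are the points where the $1$-jets of $s_0$ and $s_1$ are dependent. This gives the usual formula
\begin{equation}\label{class formula}
\mu=\int_X c_n\left(\mathcal{O}_X(1)\oplus\Omega^1_X(1)\right).
\end{equation}

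\subsection{Affine varieties}

We use two results on the topology of smooth affine varieties.

\begin{prop}[\cite{AF59}, \cite{AN62}]\label{stein}
Let $W$ be a complex manifold of dimension $k$ with a smooth strictly plurisubharmonic exhaustion $\psi$. Then $H_j(W)=0$ for $j>k$, and $H_k(W)$ is torsion free. If $b$ is a regular value of $\psi$, then $H_k(\{\psi\leq b\})\to H_k(W)$ is injective.
\end{prop}

Indeed, $W$ is obtained from any regular sublevel set by attaching cells of dimension at most $k$. The second result is the affine Lefschetz theorem (see \cite{Ham83} and \cite{DP03}).

\begin{prop}\label{affine lefschetz}
Let $P\subset\PP^K$ be a smooth connected projective variety of dimension $n\geq 2$. Let $F$ be a linear form which does not vanish identically on $P$, and let $U=P\setminus\{F=0\}$. There is a linear form $G$, with $\{G=0\}$ transverse to $P$, such that $\varphi=G/F:U\to\CC$ has the following properties.
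\begin{enumerate}
\item It has finitely many critical points. They are nondegenerate, and their values are nonzero and lie on distinct rays from $0$.
\item Up to homotopy, $U$ is obtained from $\varphi^{-1}(0)$ by attaching one $n$-cell along each radial vanishing cycle of $\varphi$.
\end{enumerate}
\end{prop}

The hyperplane $\{F=0\}$ is arbitrary here, and we recall why this causes no trouble. Choose a Whitney stratification of $P$ in which $U$ is a stratum. A general $\{G=0\}$ is transverse to all strata. On a stratum contained in $\{F=0\}$, the equation $G=tF$ does not depend on $t$. So the proper stratified map $\{G=tF\}\to\CC$ has no critical points outside $U$, and Thom's first isotopy lemma applies to it away from the critical points of $\varphi$. The condition on rays is arranged by adding a general multiple of $F$ to $G$.

\subsection{Small points in semialgebraic sets}

\begin{prop}[\cite{BPR06}, \cite{BR10}]\label{small point}
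Let $S\subset\RR^q$ be defined by a formula $(\forall u\in\RR^k)\,\Phi(p,u)$. Suppose $\Phi$ is a Boolean combination of sign conditions on $s$ polynomials of degree at most $D$, where $D\geq 2$, with integer coefficients of bit length at most $\tau$. Then every connected component of $S$ contains a point of norm at most
$$\exp\left((\tau+s)D^{Ckq}\right).$$
\end{prop}

This combines two results. Quantifier elimination \cite[Theorem 14.16]{BPR06} describes $S$ by sign conditions on polynomials of degree $D'\leq D^{Ck}$ and bit length $\tau'\leq\tau D^{Ckq}$. Their number $s'$ is at most $(sD)^{Ckq}$. Every connected component of every sign condition on such polynomials meets the ball of radius $\exp((\tau'+\log s')(2D')^{Cq})$ about the origin \cite{BR10}.

\section{Hodge norms and hyperbolic length}\label{sec:hodge}

Hyperbolic metrics have curvature $-1$.

\subsection{Variation of the Hodge norm}

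Let $V$ be a polarized real variation of Hodge structure of weight $w$ over a Riemann surface, with Hodge bundles $E^0,\dots,E^w$. Its Hodge norm is related to the polarization $Q$ by
\begin{equation}\label{self dual}
\|y\|=\max_{\|x\|=1}|Q(x,y)|.
\end{equation}
In a local coordinate $z$, the flat connection is
$$\nabla=D+\Theta\,dz+\Theta^*d\bar z.$$
Here $D$ is the Chern connection of $\bigoplus E^p$, and $\Theta$ is the sum of holomorphic maps $\Theta_p:E^p\to E^{p-1}$. Flatness of $\nabla$ says that the curvature of $D$ on $E^p$ is $K_p\,dz\wedge d\bar z$, where
$$K_p=\Theta_p^*\Theta_p-\Theta_{p+1}\Theta_{p+1}^*.$$
See \cite[Chapter 13]{CMP17}.

\begin{lemma}\label{schwarz}
Suppose the base is hyperbolic. Parallel transport along a path of hyperbolic length $\lambda$ multiplies Hodge norms by at most $e^{(w+1)\lambda/2}$.
\end{lemma}

\begin{proof}
Pass to the universal cover $\{|z|<1\}$. Let $a_p$ be the square of the operator norm of $\Theta_p$, so that $a_0=a_{w+1}=0$. Let $b_p=p(w+1-p)$, so that $b_0=b_{w+1}=0$ and $2b_p-b_{p-1}-b_{p+1}=2$. For $r<1$, let
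$$\omega(z)=\frac{r^2}{(r^2-|z|^2)^2},$$
which satisfies $\partial_z\partial_{\bar z}\log\omega=2\omega$. Let $M$ be the supremum of $a_p/(b_p\omega)$ over $1\leq p\leq w$ and $|z|<r$. We claim that $M\leq 1$.

We may assume $M>0$. Since $\omega\to\infty$ as $|z|\to r$, the supremum is attained, say at $p$ and $z_0$. Choose unit vectors $u_0\in E^p$ and $v_0\in E^{p-1}$ over $z_0$ with
$$\Theta_pu_0=\sqrt{a_p}\,v_0\quad\text{and}\quad\Theta_p^*v_0=\sqrt{a_p}\,u_0.$$
Extend $u_0$ and $\langle\cdot,v_0\rangle$ to local holomorphic sections $u$ of $E^p$ and $\xi$ of $(E^{p-1})^*$ whose covariant derivatives vanish at $z_0$. The function
$$g=\log|\xi(\Theta_pu)|^2-\log\|u\|^2-\log\|\xi\|^2$$
is smooth near $z_0$. It satisfies $g\leq\log a_p$, with equality at $z_0$. Its first term is harmonic. So at $z_0$,
\begin{align*}
\partial_z\partial_{\bar z}g&=\langle K_pu_0,u_0\rangle-\langle K_{p-1}v_0,v_0\rangle\\
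&\geq 2a_p-a_{p+1}-a_{p-1}\\
&\geq M\omega\,(2b_p-b_{p+1}-b_{p-1})=2M\omega.
\end{align*}
On the other hand $g-\log\omega$ has a local maximum at $z_0$, so $\partial_z\partial_{\bar z}g\leq 2\omega$ there. This proves the claim.

Letting $r\to 1$ and using $b_p\leq (w+1)^2/4$, we get
$$\|\Theta\|\leq\frac{w+1}{2(1-|z|^2)}.$$
A flat section $x$ satisfies $Dx=-(\Theta\,dz+\Theta^*d\bar z)x$, and $D$ is unitary. Therefore
$$\big|d\log\|x\|\big|\leq 2\|\Theta\||dz|\leq\frac{w+1}{2}\cdot\frac{2|dz|}{1-|z|^2}.$$
Integrating along the path finishes the proof.
\end{proof}

\subsection{Hyperbolic length of a segment}

We will use the well-separated pair decomposition of Callahan and Kosaraju, in the following form.

\begin{prop}[\cite{CK95}]\label{pairs}
For every finite $\Sigma\subset\CC$ there is a set $\mathcal{W}$ of at most $C|\Sigma|$ ordered pairs of distinct points of $\Sigma$ with this property. For all distinct $x,y\in\Sigma$, some $(u,v)\in\mathcal{W}$ satisfies $|u-x|\leq|x-y|/4$ and $|v-y|\leq|x-y|/4$.
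\end{prop}

\begin{lemma}\label{segment}
Let $\Sigma\subset\CC$ be finite with $|\Sigma|\geq 2$, and let $R\geq 16$. Let $I$ be a straight segment such that
$$1/(2R)\leq|z-x|\leq 3R$$
for all $z\in I$ and $x\in\Sigma$. Then the length of $I$ in the hyperbolic metric of $\CC\setminus\Sigma$ is at most $C|\Sigma|\log\log R$.
\end{lemma}

\begin{proof}
Let $\rho$ be the density of the hyperbolic metric. Fix $z\in I$. Let $x\in\Sigma$ be a point nearest to $z$, and let $r=|z-x|$. Choose $y\in\Sigma\setminus\{x\}$ to minimize
$$\beta=\left|\log\frac{r}{|x-y|}\right|.$$
The disk of radius $r$ about $z$ and the annulus $re^{-\beta}<|\zeta-x|<re^\beta$ both avoid $\Sigma$. Comparing with their hyperbolic metrics gives the estimate of Beardon and Pommerenke \cite{BP78},
$$\rho(z)\leq\frac1r\min\left(2,\frac{\pi}{2\beta}\right)\leq\frac{4}{r(1+\beta)}.$$

Let $(u,v)\in\mathcal{W}$ be the pair which Proposition \ref{pairs} assigns to $(x,y)$. Then $|u-x|\leq r$. Otherwise $r<|u-x|<|y-x|$, contrary to the choice of $y$. Hence $r\leq|z-u|\leq 2r$. Also $|u-v|$ is within a factor $2$ of $|x-y|$. It follows that
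\begin{equation}\label{density}
\rho(z)\leq C\sum_{(u,v)\in\mathcal{W}}g_{u,v}(z),\qquad g_{u,v}(z)=\frac{1}{|z-u|\left(1+\left|\log\frac{|z-u|}{|u-v|}\right|\right)}.
\end{equation}

Fix $(u,v)$. Let $z_*$ be the point nearest to $u$ on the line containing $I$, and let $r_0=\max(|z_*-u|,1/(2R))$. On $I$ we have $g_{u,v}\leq 1/r_0$. So the part of $I$ within distance $r_0$ of $z_*$ contributes at most $2$ to $\int_Ig_{u,v}|dz|$. The rest of $I$ consists of at most two segments. On each of them $\eta=\log|z-u|$ is monotone, and $|dz|/|z-u|\leq\sqrt2\,|d\eta|$. Moreover $\eta$ stays in an interval $J$ of length $\log(6R^2)$. Thus
$$\int_Ig_{u,v}|dz|\leq 2+2\sqrt2\int_J\frac{d\eta}{1+\big|\eta-\log|u-v|\big|}\leq C\log\log R.$$
Now sum over $\mathcal{W}$ in \eqref{density}.
\end{proof}

\section{Lower bounds}

\begin{proof}[Proof of Theorem \ref{lower bound}]
Let
$$Z_0=\{(u,v)\in\CC^3\times\CC^3\mid u\cdot u=v\cdot v=1,\ u\cdot v=0\}.$$
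This is $SO_3(\CC)$, which is smooth and homotopy equivalent to $\RR\PP^3$. So $H^5_c(Z_0)\simeq H_1(Z_0)\simeq\ZZ/2$. Add the equations $x_i^m=1$ for the remaining $N-6$ coordinates. The result is a disjoint union of $m^{N-6}$ copies of $Z_0$, which proves the first statement.

For the second, fix an Enriques surface $S\subset\PP^b$ cut out by quadrics. It has $H_1(S)\simeq\ZZ/2$. Let $j$ be the largest integer with $(b+1)(j+1)\leq N+1$, and let $V\subset\PP^j$ be a smooth hypersurface of degree $m$. The Segre embedding of $S\times V$ in $\PP^N$ is defined by equations of degree at most $m$. For $m\geq 3$ and $j\geq 2$, the middle Betti number of $V$ is at least
$$\frac{m-1}{m}\left((m-1)^j-1\right)\geq\frac12 m^{j/2}.$$
By the K\"unneth formula, $H_*(S\times V)$ contains this many copies of $\ZZ/2$. Since $j\geq cN$ for large $N$, the second statement follows.
\end{proof}

\section{Upper bounds for intersection numbers via Hodge norms}

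\subsection{Separated pencils}\label{sec:separated}

\begin{lemma}\label{separated}
For an $R$-separated Lefschetz pencil with $\mu$ critical values on a variety of dimension $n$, the radial vanishing cycles satisfy
$$|Q(\delta_i,\delta_j)|\leq\exp(Cn\mu\log\log R).$$
\end{lemma}

\begin{proof}
Let $\Sigma=\{t_1,\dots,t_\mu,2R\}$. The extra point ensures that $\CC\setminus\Sigma$ is hyperbolic. Over $\CC\setminus\Sigma$, the primitive parts of the groups $H^{n-1}(Y_t;\RR)$ form a variation of Hodge structure of weight $n-1$, polarized by $\pm Q$.

Let $z_i$ be the point of $[0,t_i]$ at distance $1/(2R)$ from $t_i$. Let $\delta$ be the parallel transport of $\delta_i$ to $z_i$ along the segment. The circle through $z_i$ centered at $t_i$ encloses no other point of $\Sigma$, and stays at distance at least $1/(2R)$ from $\Sigma$. So the hyperbolic density on it is at most $4R$, and its hyperbolic length is at most $4\pi$. By Lemma \ref{schwarz}, its monodromy $T$ has norm at most $e^{2\pi n}$. By Proposition \ref{pencil facts}(3) and \eqref{self dual},
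$$\|\delta\|^2=\|T-1\|\leq 1+e^{2\pi n}.$$

The segment $[0,z_i]$ satisfies the hypothesis of Lemma \ref{segment}. Applying Lemma \ref{schwarz} to it, we find that in the fiber over $0$,
$$\|\delta_i\|\leq\exp(Cn\mu\log\log R).$$
Finally, $|Q(\delta_i,\delta_j)|\leq\|\delta_i\|\|\delta_j\|$ by \eqref{self dual}.
\end{proof}

\subsection{A family of double covers}\label{sec:family}

Fix $a\geq 2$ and $2\leq n\leq 2N$. Let $\Pi=\PP^N\times\PP^N$ and $\LL=\mathcal{O}(a,1)$. Let $E$ be the total space of $\LL$, and let $z$ be the tautological section of the pullback of $\LL$ to $E$. The space
$$\Gamma=H^0(\Pi,\LL)\oplus\CC z$$
embeds $E$ in a projective space, as the cone over $\Pi$ with its vertex removed.

A parameter is a tuple
$$p=(G_{n+1},\dots,G_{2N},B,s_0,s_1)$$
with $G_i\in H^0(\Pi,\LL)$, $B\in H^0(\Pi,\LL^2)$ and $s_0,s_1\in\Gamma$. It defines the projective set
$$X_p=\{G_{n+1}=\dots=G_{2N}=0,\ z^2=B\}\subset E.$$

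\begin{definition}
A parameter $p$ is admissible if the differentials of these equations are independent along $X_p$, and $(s_0,s_1)$ is a radial Lefschetz pencil on $X_p$.
\end{definition}

For admissible $p$, the variety $X_p$ has dimension $n$. It is connected, being a double cover of a smooth connected complete intersection with nonempty branch locus.

\begin{lemma}\label{counts}
The space of parameters has real dimension at most $(Ca)^N$. For an admissible parameter, the number of critical values is at most $(Ca)^N$.
\end{lemma}

\begin{proof}
The first statement follows from
$$\dim H^0(\Pi,\LL)\leq\dim H^0(\Pi,\LL^2)\leq(2a+1)^N(N+1)^2.$$
For the second, let $h_1$ and $h_2$ be the hyperplane classes of the two factors of $\Pi$, and let $L=ah_1+h_2$. The relative tangent bundle of $E$ over $\Pi$ is $\LL$, and the normal bundle of $X_p$ in $E$ is $\LL^{\oplus(2N-n)}\oplus\LL^2$. By the Euler sequences of the two factors,
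$$c\left(\LL\oplus(\Omega^1_{X_p}\otimes\LL)\right)=\frac{(1+L-h_1)^{N+1}(1+L-h_2)^{N+1}}{1-L^2}.$$
As a power series in $h_1$ and $h_2$, this has nonnegative coefficients. They are at most those of $(1+L)^{2N+2}/(1-L^2)$, whose term of degree $n$ is at most $2^{2N+2}L^n$. The class of $X_p$ pushes forward to $2L^{2N-n}$ on $\Pi$. So \eqref{class formula} gives
\[\mu\leq 2^{2N+3}\int_\Pi L^{2N}=2^{2N+3}\binom{2N}{N}a^N.\qedhere\]
\end{proof}

\subsection{Removing the dependence on the separation}\label{sec:uniform}

\begin{theorem}\label{intersection bound}
For every admissible parameter, the radial vanishing cycles satisfy
$$|Q(\delta_i,\delta_j)|\leq\exp\left((Ca)^{2N}\log a\right).$$
\end{theorem}

\begin{proof}
Let $S\subset\RR^q$ be the set of pairs $(p,R)$ such that $R\geq 16$, the parameter $p$ is admissible and its pencil is $R$-separated. The coordinates of $p$ are the real and imaginary parts of the coefficients of its entries in the monomial bases. By Lemma \ref{counts}, $q\leq(Ca)^N$.

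We describe $S$ by a formula. Cover $E$ by its $(N+1)^2$ standard charts, each a copy of $\CC^{2N+1}$. In a chart, write $e=(e_1,\dots,e_{2N-n+1})$ for the equations of $X_p$. A point $u$ is critical with value $t$ if $e(u)=0$, $s_0(u)\neq 0$, $s_1(u)=ts_0(u)$, and there is a vector of multipliers $\lambda$ for which
$$\Lambda=s_1-ts_0-\lambda\cdot e$$
has vanishing differential at $u$. A pair $(p,R)$ with $R\geq 16$ lies in $S$ if and only if none of the following exists.
\begin{enumerate}
\item A common zero of one of the three systems $e$, $(e,s_0)$ and $(e,s_0,s_1)$, together with a nontrivial linear relation between the differentials of that system.
\item A critical point $u$ with value $t$ and multipliers $\lambda$, together with a nonzero vector $v\in\ker de(u)$ and a vector $\nu$ such that $\operatorname{Hess}\Lambda(u)(v,\cdot)=\nu\cdot de(u)$.
\item A critical point whose value satisfies $R^2|t|^2<1$ or $|t|^2>R^2$.
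\item Two different critical points with values $t$ and $t'$, together with $\kappa\in[0,1]$ such that $R^2|t'-\kappa t|^2<1$.
\end{enumerate}
The same quantified variables can be used for every chart and every pair of charts. So $S$ is defined by a formula as in Proposition \ref{small point}, with
$$k\leq CN,\qquad D\leq Ca,\qquad \tau\leq Ca,\qquad s\leq CN^C.$$
Hence every connected component of $S$ contains a point $(p',R')$ with
$$\log\log R'\leq CNq\log a\leq(Ca)^N\log a.$$

Now let $p$ be admissible, and choose $R$ with $(p,R)\in S$. Connected components of semialgebraic sets are path connected, so $(p,R)$ can be joined in $S$ to such a point $(p',R')$. Along this path the varieties $X_p$ and $Y_0$ remain smooth. The critical values move continuously, and the segments $[0,t_i]$ meet only at $0$. So the radial vanishing cycles are locally constant along the path. It follows that $p$ and $p'$ have the same intersection numbers, up to sign and ordering. Lemma \ref{separated} applied to $p'$, together with Lemma \ref{counts}, gives the stated bound.
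\end{proof}

\section{Upper bounds for torsion via intersection numbers}\label{sec:torsion}

Our aim in this section is the following statement. Theorem \ref{upper bound} is deduced from it in Section \ref{sec:final}.

\begin{theorem}\label{complement}
Let $F\in H^0(\Pi,\LL)$ be any nonzero section, and let $U=\Pi\setminus\{F=0\}$. Then
$$\log\tors H_*(U)\leq(Ca)^{3N}\log a.$$
\end{theorem}

\subsection{Linear sections}

Embed $\Pi$ by $\LL$. Applying Proposition \ref{affine lefschetz} repeatedly, we obtain sections $G_{2N},\dots,G_2$ of $\LL$ and smooth connected varieties
$$P_n=\{G_{n+1}=\dots=G_{2N}=0\},\qquad U_n=P_n\setminus\{F=0\}$$
of dimension $n$, for $1\leq n\leq 2N$. Up to homotopy, $U_n$ is obtained from $U_{n-1}$ by attaching $n$-cells. Therefore
$$H_{n-1}(U)\simeq H_{n-1}(U_n)$$
for $2\leq n\leq 2N$. The group $H_0(U)$ is torsion free, and so are the groups $H_j(U)$ for $j\geq 2N$, by Proposition \ref{stein}.

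Fix $n$ with $2\leq n\leq 2N$. Let $\varphi=G_n/F:U_n\to\CC$, so that $\varphi^{-1}(0)=U_{n-1}$. Let
$$H=H_{n-1}(U_{n-1}),$$
and let $\gamma_1,\dots,\gamma_\nu\in H$ be the radial vanishing cycles of $\varphi$. The group $H$ is free abelian of finite rank by Proposition \ref{stein}, and
\begin{equation}\label{presentation}
H_{n-1}(U)\simeq H/\langle\gamma_1,\dots,\gamma_\nu\rangle.
\end{equation}

Let $c_i$ be the critical value corresponding to $\gamma_i$. Fix a closed Morse ball around its critical point. Also fix a continuous family of spheres
$$S_{i,\kappa}\subset\varphi^{-1}(\kappa c_i),\qquad 0\leq\kappa\leq\kappa_0<1,$$
such that $S_{i,0}$ represents $\gamma_i$ and $S_{i,\kappa_0}$ is a standard sphere in the interior of the Morse ball.

\subsection{A smooth double cover}\label{sec:cover}

Give $\LL^2$ the Fubini-Study metric. For $B\in H^0(\Pi,\LL^2)$ and $\varepsilon>0$, let
$$A_B=\{u\in P_{n-1}\mid\|B(u)\|^2\geq\varepsilon\}.$$
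The function $\|F^2\|^2$ on $P_{n-1}$ is smooth and semialgebraic, so it has finitely many critical values. Fix $\varepsilon$ smaller than all the positive ones, and so small that every $S_{i,0}$ lies in the interior of $A_{F^2}$. Then $A_{F^2}$ is a deformation retract of $U_{n-1}$. For $B$ close to $F^2$, the number $\varepsilon$ is a regular value of $\|B\|^2$, and $A_B$ differs from $A_{F^2}$ by a small isotopy. So the inclusion gives
$$H_{n-1}(A_B)\simeq H,$$
and $A_B$ still contains the $S_{i,0}$.

Fix a relatively compact open set $\Omega\subset U_n$ containing $A_{F^2}$, the Morse balls and all the $S_{i,\kappa}$. By Bertini's theorem, there are sections $B$ arbitrarily close to $F^2$ whose zero sets are transverse to $P_n$ and to $P_{n-1}$. For such $B$, the double covers
$$X=\{z^2=B\}\to P_n\quad\text{and}\quad Y=X\cap\{G_n=0\}\to P_{n-1}$$
are smooth. Let $s_1=G_n$. By Section \ref{sec:pencils}, there are $s_0\in\Gamma$ arbitrarily close to $F$ for which $(s_0,s_1)$ is a radial Lefschetz pencil on $X$. Then
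$$p=(G_{n+1},\dots,G_{2N},B,s_0,s_1)$$
is admissible, with $X_p=X$ and $Y_0=Y$. Let $\delta_1,\dots,\delta_\mu\in H_{n-1}(Y)$ be its radial vanishing cycles.

When $|B/F^2-1|<1/2$ on $\overline\Omega$, the cover has a holomorphic section
$$\sigma:\Omega\to X,\qquad z=F\sqrt{B/F^2},$$
where we take the principal square root. We may assume that $A_B\subset\Omega$. Restricting $\sigma$ to $A_B$ gives a homomorphism
$$\sigma_*:H\to H_{n-1}(Y).$$
In the next two lemmas $(B,s_0)$ is taken sufficiently close to $(F^2,F)$. We will not need to know how close, because Theorem \ref{intersection bound} holds for every admissible parameter.

\begin{lemma}\label{injective}
The map $\sigma_*:H\otimes\QQ\to H_{n-1}(Y;\QQ)$ is injective.
\end{lemma}

\begin{proof}
Let $\iota$ be the covering involution of $Y$. Let $D=Y\cap\{z=0\}$ be its fixed divisor, and let $W=Y\setminus D$. The function $\psi=-\log\|B\|^2$ is a strictly plurisubharmonic exhaustion of $W$, and
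$$\{\psi\leq-\log\varepsilon\}=\sigma(A_B)\sqcup\iota\sigma(A_B).$$
Let $\gamma\in H\otimes\QQ$ be nonzero. By Proposition \ref{stein}, the class $\sigma_*\gamma-\iota_*\sigma_*\gamma$ is nonzero in $H_{n-1}(W;\QQ)$. It is anti-invariant under $\iota$.

The kernel of $H_{n-1}(W;\QQ)\to H_{n-1}(Y;\QQ)$ is the image of $H_n(Y,W;\QQ)$. By the Thom isomorphism the latter group is $H_{n-2}(D;\QQ)$. The involution acts trivially on it, since $\iota$ fixes $D$ and preserves the orientation of its normal bundle. So the kernel contains no nonzero anti-invariant class. Hence $\sigma_*\gamma-\iota_*\sigma_*\gamma$ is nonzero in $H_{n-1}(Y;\QQ)$, and so is $\sigma_*\gamma$.
\end{proof}

\begin{lemma}\label{persist}
Up to sign, each $\sigma_*\gamma_i$ is one of $\delta_1,\dots,\delta_\mu$.
\end{lemma}

\begin{proof}
Let $\varphi'=(s_1/s_0)\circ\sigma$. As $(B,s_0)\to(F^2,F)$, this holomorphic function converges to $\varphi$ uniformly on $\Omega$. So $\varphi'$ has exactly one critical point in the $i$th Morse ball. It is nondegenerate, and its value $c_i'$ is close to $c_i$.

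The function $\varphi$ is a submersion along the compact set $\bigcup_\kappa S_{i,\kappa}$. By the implicit function theorem, applied in the directions normal to the fibers, we may push each $S_{i,\kappa}$ to a nearby sphere
$$S'_{i,\kappa}\subset(\varphi')^{-1}(\kappa c_i'),$$
continuously in $\kappa$. Since $\varphi$ and $\varphi'$ have the same zero set in $\Omega$, we have $S'_{i,0}=S_{i,0}$. Morse coordinates can be chosen to depend continuously on the function. So $S'_{i,\kappa_0}$ is close to a standard sphere of $\varphi'$, and hence homotopic to it in its fiber.

The map $\sigma$ is an open embedding, so $c_i'$ is a critical value of the pencil. As the pencil is radial, no other critical value lies on $[0,c_i']$. The family $\sigma(S'_{i,\kappa})$ now shows that $\sigma(S_{i,0})$ represents the radial vanishing cycle of $c_i'$.
\end{proof}

\subsection{Proof of Theorem \ref{complement}}

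Let $K\subset H$ be the subgroup generated by the $\gamma_i$. Let $r$ be its rank, and let $\overline K=H\cap(K\otimes\QQ)$. By \eqref{presentation},
$$\tors H_{n-1}(U)=[\overline K:K].$$
We may assume that $r\geq 1$ and that $\gamma_1,\dots,\gamma_r$ are linearly independent.

By Lemmas \ref{injective} and \ref{persist}, the classes $\sigma_*\gamma_1,\dots,\sigma_*\gamma_r$ are linearly independent radial vanishing cycles of $p$. In particular $r\leq\mu$. By Proposition \ref{pencil facts}(2), there are indices $k_1,\dots,k_r$ for which the matrix
$$M=\big(Q(\sigma_*\gamma_i,\delta_{k_j})\big)_{1\leq i,j\leq r}$$
is nonsingular. So the homomorphism
$$\overline K\to\ZZ^r,\qquad\gamma\mapsto\big(Q(\sigma_*\gamma,\delta_{k_j})\big)_j$$
is injective. It sends $\langle\gamma_1,\dots,\gamma_r\rangle$ to a subgroup of index $|\det M|$. Therefore
$$[\overline K:K]\leq|\det M|\leq\left(\mu\max_{i,j}|Q(\delta_i,\delta_j)|\right)^\mu.$$
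By Lemma \ref{counts} and Theorem \ref{intersection bound},
$$\log\tors H_{n-1}(U)\leq(Ca)^{3N}\log a.$$
Summing over the $2N-1$ values of $n$ only changes $C$. This proves Theorem \ref{complement}.

\subsection{Proof of Theorem \ref{upper bound}}\label{sec:final}

We may assume that $Z$ is not the whole ambient space.

First let $Z\subset\PP^N$. Multiplying the equations by monomials, we see that $Z$ is the base locus of a linear system of forms of degree exactly $m$. Any $N+1$ general members $f_0,\dots,f_N$ of this system have common zero set $Z$. Take $a=m$ and
$$F(x,y)=y_0f_0(x)+\dots+y_Nf_N(x).$$
The first projection maps $U=\Pi\setminus\{F=0\}$ onto $\PP^N\setminus Z$. It is a locally trivial bundle whose fibers are complements of hyperplanes in $\PP^N$. So it is a homotopy equivalence, and Theorem \ref{complement} gives
\begin{equation}\label{projective complement}
\log\tors H_*(\PP^N\setminus Z)\leq(Cm)^{3N}\log m.
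\end{equation}
Next, consider the exact sequence
$$H^k(\PP^N)\to H^k(Z)\to H^{k+1}_c(\PP^N\setminus Z)\simeq H_{2N-k-1}(\PP^N\setminus Z).$$
For $k>2\dim Z$ the middle group vanishes. For $k\leq 2\dim Z$ the first map is injective, because subvarieties of $Z$ have positive degree. In both cases the image of the first map is torsion free. So the torsion of $H^k(Z)$ injects into the last group, and the projective case follows from \eqref{projective complement}.

Now let $Z\subset\CC^N$. Homogenize its equations using a new variable $x_0$, and multiply each of them by $x_0$. This defines a set $Z'\subset\PP^N$ by equations of degree at most $m+1$, with
$$\PP^N\setminus Z'=\CC^N\setminus Z.$$
So \eqref{projective complement}, with a larger $C$, bounds the torsion of $H_*(\CC^N\setminus Z)$. For $k\leq 2N-2$ we have
$$H^k_c(Z)\simeq H^{k+1}_c(\CC^N\setminus Z)\simeq H_{2N-k-1}(\CC^N\setminus Z),$$
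and for larger $k$ the group $H^k_c(Z)$ vanishes. This proves Theorem \ref{upper bound}.

\subsection{Smooth projective varieties}

\begin{proof}[Proof of Corollary \ref{degree}]
A general linear projection embeds $X$ in $\PP^{2n+1}$ with degree $d$. The image is the intersection of the cones over it with general linear vertices of dimension $n-1$. These cones are hypersurfaces of degree at most $d$. Apply Theorem \ref{upper bound} with $N=2n+1$ and $m=d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{good prime}]
For $1\leq j\leq n$, let $X_j$ be a general linear section of $X$ of dimension $j$. Let $A_j$ be the cokernel of
$$h:H^{j-1}(X_j)\to H^{j+1}(X_j).$$
This group is finite by the hard Lefschetz theorem. Let $V_j\subset\CC^{N+1}$ be the affine cone over $X_j$, which is defined by equations of degree at most $m$. The Gysin sequence of $V_j\setminus\{0\}\to X_j$ embeds $A_j$ in $H^{j+1}(V_j\setminus\{0\})$. Since $V_j\setminus\{0\}$ is a smooth variety,
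$$|A_j|\leq\tors H^*(V_j\setminus\{0\})=\tors H^*_c(V_j\setminus\{0\})\leq\tors H^*_c(V_j).$$
For the last inequality, note that removing a point does not change $H^k_c$ for $k\geq 2$, and that $H^0_c$ and $H^1_c$ are torsion free.

Let $M=|A_1|\cdots|A_n|\cdot\tors H^*(X)$. By Theorem \ref{upper bound},
$$\log M\leq(Cm)^{3N+3}\log m.$$
By Chebyshev's estimate, the product of the primes up to $x\geq 2$ is at least $e^{cx}$. So some prime $\ell\leq(Cm)^{3N+3}\log m$ does not divide $M$. For this prime, $H^*(X;\mathbb{F}_\ell)=H^*(X)\otimes\mathbb{F}_\ell$.

Let $1\leq k\leq n$ and $j=n-k+1$. The weak Lefschetz theorem identifies $H^{n-k}(X)$ with $H^{j-1}(X_j)$. Under this identification,
$$\int_X\alpha\,\beta\,h^k=\int_{X_j}\alpha\,\beta\,h.$$
Work modulo torsion. By Poincar\'e duality, the discriminant of the form on the left is the determinant of $h^k:H^{n-k}(X)\to H^{n+k}(X)$, up to sign. The discriminant of the form on the right divides $|A_j|$. So this determinant is prime to $\ell$, and $h^k$ is an isomorphism modulo $\ell$.
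\end{proof}

\end{document}
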